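\documentclass[oneside,a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\sh}{\mathsf t}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[The ballisticity threshold of planar RWRE]{The ballisticity threshold of planar RWRE at weak disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Random walk in random environment, ballisticity conditions, renormalization.}
\subjclass[2020]{60K37, 60F17, 82C41.}

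\begin{abstract}
We study a random walk on $\Z^2$ in an i.i.d.\ environment which is a small perturbation of the simple random walk. Neither a symmetry nor a lower bound on the drift is assumed. We prove that either Sznitman's ballisticity condition $(T)$ holds, or the diffusively rescaled walk converges to Brownian motion in almost every environment. We then locate the border between the two cases. If the local drift has a nondegenerate covariance and its mean $\lambda$ is varied by reweighting the law, then $(T)$ fails at exactly one value $\lambda_c$. Near this value the speed is of order $|\lambda-\lambda_c|/\log(1/|\lambda-\lambda_c|)$. Thus the linear response vanishes, as physicists predicted in the 1980s.
\end{abstract}

\maketitle

\section{Introduction}

A basic problem about random walk in random environment (RWRE) is to decide from the law of the environment whether the walk is ballistic, that is, whether it has a nonzero velocity. On $\Z$ this was done by Solomon \cite{So75}. For uniformly elliptic i.i.d.\ environments in dimension $d\ge2$, Sznitman \cite{Sz01,Sz02} introduced the conditions $(T)$ and $(T')$ on the probability of leaving a slab backwards, and showed that they imply ballisticity and a central limit theorem. Berger, Drewitz and Ram\'\i rez \cite{BDR14} derived $(T')$ from a polynomial bound, and Guerra and Ram\'\i rez \cite{GR20} derived $(T)$ from $(T')$. The recent preprint \cite{O26} obtains ballisticity from directional transience alone. These results relate the notions of ballisticity to each other. They leave two questions open: which laws satisfy them, and what does the walk do when they fail?

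Both questions have been studied for small perturbations of the simple random walk. Ballisticity is known when the mean local drift is large enough compared with a power of the strength of the disorder \cite{K81,Sz03,Sa04,RS19}. The mean drift does not decide the matter in general: in high dimensions there are ballistic walks for which it vanishes \cite{BSZ03}. On the non-ballistic side, Bricmont and Kupiainen \cite{BK91} proved an invariance principle for isotropic laws in $d\ge3$. Related results, again for $d\ge 3$ and under symmetry assumptions, are in \cite{SZ06,BZ07,BB15}. In the plane the disorder does not contract under the linearized renormalization map. Formal second order computations of Derrida and Luck \cite{DL83}, Luck \cite{L83} and Fisher \cite{F84} predict that it decays logarithmically, and that a small bias $\lambda$ produces a speed of order $|\lambda|/\log(1/|\lambda|)$; see the review \cite{BG90}. By contrast, Guo \cite{G16} proved linear response for perturbations of balanced and of ballistic environments.

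In this article we answer both questions for planar walks at weak disorder. Every such walk either satisfies $(T)$ or is diffusive with zero velocity. Along natural two-parameter families of laws the second case occurs at a single point, and the velocity near that point has the predicted logarithmic correction.

The proof follows the effective drift, the effective disorder and the response to the bias through a sequence of scales. If the drift ever becomes dominant, we deduce $(T)$ from a finite-size criterion whose hypotheses do not deteriorate with the scale.

Section \ref{s:results} states the results and Section \ref{s:proof} contains the proofs.

\section{Notation and results}\label{s:results}

Let $U=\{\pm e_1,\pm e_2\}$. For $\epsilon\le1/8$, let $\mathcal M_\epsilon$ be the set of laws $\mu$ of a random probability vector on $U$ whose entries all lie within $\epsilon$ of $1/4$. The environment $\omega=(\omega(x))_{x\in\Z^2}$ has law $\PP=\mu^{\otimes\Z^2}$. Under the quenched law $P_{x,\omega}$ the walk $X$ starts at $x$ and jumps from $y$ to $y+e$ with probability $\omega(y,e)$. The annealed law is $P_x=\E P_{x,\omega}$. The local drift is $d(x)=\sum_e\omega(x,e)e$. We write $\bar d$ for its mean and $\Gamma$ for its covariance matrix. The symbol $|\cdot|$ is the Euclidean or operator norm, while $\dist$ and the closed boxes $B(z,r)$ refer to the supremum norm.

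For a unit vector $l$ and $a,L>0$, let $\mathcal A(l,a,L)$ be the event that $X\cdot l$ goes below $-aL$ before it exceeds $L$. Condition $(T)$ holds if there is a nonempty open set of directions $l$ for which $P_0[\mathcal A(l,1,L)]$ decays exponentially in $L$. We use the following known facts about uniformly elliptic i.i.d.\ environments in $d\ge2$.
\begin{itemize}
\item[(F1)] If $P_0[\mathcal A(l,a,L)]$ decays faster than every power of $L$, for all $a>0$ and all $l$ in a nonempty open set, then $(T')$ holds \cite{BDR14}, and hence $(T)$ holds \cite{GR20}.
\item[(F2)] Under $(T)$, $X_n/n$ converges a.s.\ to a deterministic $v\ne0$ and the regeneration times have all moments \cite{Sz01}. Consequently $(X_{[nt]}-ntv)/\sqrt n$ converges in law to a Brownian motion for $\PP$-a.e.\ $\omega$ \cite{RAS09}.
\end{itemize}

\begin{theorem}\label{t:dich}
There is $\epsilon_0>0$ such that for $\epsilon\le\epsilon_0$ and $\mu\in\mathcal M_\epsilon$ exactly one of the following holds.
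\begin{itemize}
\item[(i)] Condition $(T)$ is satisfied.
\item[(ii)] For $\PP$-a.e.\ $\omega$, the law of $(X_{[nt]}/\sqrt n)_{t\ge0}$ under $P_{0,\omega}$ converges to that of a centered Brownian motion with a deterministic nondegenerate covariance.
\end{itemize}
In case (ii) one has $|\bar d|\le\epsilon^{7/4}$.
\end{theorem}

By (F2), a quenched invariance principle therefore holds for every law in $\mathcal M_{\epsilon_0}$. To find the border between the two cases, suppose that
\begin{equation}\label{nondeg}
\mu\in\mathcal M_\epsilon,\qquad \Gamma\ge\chi\epsilon^2I,\qquad |\bar d|\le\epsilon^{3/2},
\end{equation}
and for $|\lambda|\le\epsilon^{3/2}$ define
$$
\mu_\lambda=\big(1+(\lambda-\bar d)\cdot\Gamma^{-1}(d-\bar d)\big)\,\mu .
$$
For small $\epsilon$ this is a law in $\mathcal M_\epsilon$, and its mean local drift is $\lambda$.

\begin{theorem}\label{t:thr}
For every $\chi>0$ there is $\epsilon_1>0$ such that the following holds under \eqref{nondeg} with $\epsilon\le\epsilon_1$. There is exactly one $\lambda_c$ in the disc $|\lambda|\le\epsilon^{3/2}$ for which $\mu_{\lambda_c}$ does not satisfy $(T)$. Moreover, there is an invertible matrix $\mathsf M$ such that the velocity under $\mu_\lambda$ satisfies
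$$
v(\lambda)=\frac{\mathsf M(\lambda-\lambda_c)+o(|\lambda-\lambda_c|)}{\log(1/|\lambda-\lambda_c|)}\qquad\text{as }\lambda\to\lambda_c .
$$
\end{theorem}

In particular, $(T)$ holds on a dense subset of the laws \eqref{nondeg}. If $\mu$ is invariant under $e\mapsto-e$, then $\lambda_c=0$, so an arbitrarily small bias gives $(T)$. For example, let each site choose $f\in U$ with probability $p_f\ge\chi$, and set $\omega(x,e)=\frac14+\epsilon\,e\cdot f$. If $\epsilon$ is small in terms of $\chi$ alone, this walk is ballistic if and only if $p_f\ne p_{-f}$ for some $f$. Note that the bias in Theorem \ref{t:thr} acts by reweighting the law. We do not treat the response to a deterministic shift of every $\omega(x)$.

We now describe the method. As in \cite{BK91}, we expand the walk at one scale around a homogeneous walk at a smaller scale. The use of H\"older operator norms comes from \cite{SZ06}, and the replacement of bad regions by good ones from \cite{SZ06,BZ07}. At length $L$ the effective disorder has variance of order $1/\log L$, and we can only bound the probability of a bad box by a power of $1/\log L$. This causes three difficulties.

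First, traps are frequent. We control them by planarity, using the classical argument that a level set of a harmonic function crosses every circle of an annulus. Second, the response to the bias is a covariance, by Russo's formula, and it is much smaller than its Cauchy--Schwarz bound. We follow it using Richardson extrapolation, which removes the local terms of the expansion, and the local dependence argument of Stein's method. The terms that remain are the one-loop terms found in \cite{DL83,L83,F84}. Third, the criteria of \cite{Sz02,BDR14} need probabilities which are polynomially small in $L$, so they do not apply at the scale where the drift takes over. We bridge this gap by a renormalization in the style of \cite{DK89,BDR14}. There we meet the overlapping slabs which were the main obstacle in \cite{GR20}, and we decouple them with a Hilbert--Schmidt norm.

\section{Proof of Theorems \ref{t:dich} and \ref{t:thr}}\label{s:proof}

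Section \ref{s:trap} controls traps. Section \ref{s:seed} proves the estimate which leads from one scale to the next, and Section \ref{s:rec} iterates it. Section \ref{s:crit} gives the criterion for $(T)$, and Section \ref{s:final} concludes.

We run the walk in continuous time, with generator
$$
\cL f(x)=4\sum_e\omega(x,e)\big(f(x+e)-f(x)\big).
$$
This multiplies the velocity by $4$ and affects none of the assertions. Let $T_B$ and $H_B$ be the exit and hitting times of $B$. Let $K_\tau=(1-\tau\cL)^{-1}$, which is the transition kernel over an independent exponential time $\zeta$ of mean $\tau$. The norm of $L^q(\PP)$ is $\|\cdot\|_q$. We write $\mathrm{BM}(D,u)$ for the diffusion with generator $\nabla\cdot D\nabla+u\cdot\nabla$.

\subsection{Trap estimates}\label{s:trap}

A \emph{scale} is a power $r=M^j$, $j\ge0$, of a large integer $M$. Define
\begin{align*}
e^{-h(z,r)}&=\min_{x\in B(z,r)}\ \min_\pi P_{x,\omega}[H_\pi<T_{B(z,3r)}],\\
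W(z,r)&=r^{-2}\max_xE_{x,\omega}\int_0^{T_{B(z,5r)}}\one_{B(z,r)}(X_t)\,dt,\\
1/\xi(z,r)&=\min_{x\notin B(z,5r)}P_{x,\omega}[T_{B(z,10Mr)}<H_{B(z,2r)}],
\end{align*}
where $\pi$ ranges over nearest neighbor paths from $B(z,r)$ to $B(z,2r)^c$. Call $(z,r)$ \emph{slow} if $P_{x,\omega}[T_{B(z,2r)}>r^2]\ge1/C_0$ for all $x\in B(z,r)$. Call it \emph{regular} if it is slow and $h\le C_0$, $W\le C_0$, $\xi\le\sqrt M/2$. The scale $r$ is \emph{$\delta$-regular} if $(0,r)$ is regular with probability at least $1-\delta$.

We fix absolute constants $C_0$, then $M$ (as large as needed below), then $c_1>0$, so that these inequalities hold with room to spare in two situations:
\begin{itemize}
\item for the simple random walk, at every scale;
\item at large scales $r$, whenever $X_{r^2t}/r$ is close enough in law, uniformly over starting points in $B(z,10Mr)$, to some $\mathrm{BM}(D,u)$ with $|D-I|\le1/5$ and $|u|\le c_1$.
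\end{itemize}
For $h$ this uses planarity: with probability bounded below the walk makes a circuit in $B(z,2r)\setminus B(z,r)$, and such a circuit meets every $\pi$. The bound on $W$ follows from a lower bound on the probability to exit in time $r^2$. The escape probability defining $\xi$ is at least $c/\log M$.

\begin{proposition}\label{p:trap}
There is $\alpha\in(0,1/5)$ such that for every $A$ there are $\delta,c,C>0$ with the following property. Let $L=\sqrt\tau\ge4$ and suppose that all scales $r\le L$ are $\delta$-regular.
\begin{itemize}
\item[(a)] For these scales $\|W(0,r)\|_A\le C$, and $\E\exp(A\sum_{i=1}^nh(z_i,r))\le C^n$ for distinct $z_i\in r\Z^2$.
\item[(b)] There is a random $\mathcal C$ with $\|\mathcal C\|_A\le C$ such that for all functions $u$, all $z\in B(0,L)$ and $x,y\in B(z,L)$,
$$
|u(x)-u(y)|\le\mathcal C\,(|x-y|/L)^\alpha\max_{B(z,2L)}(|u|+\tau|\cL u|).
$$
\item[(c)] $\E\max_{x\in B(0,L)}P_{x,\omega}[T_{B(0,\rho L)}<\zeta]\le Ce^{-c\rho}$ for $\rho\ge1$.
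\item[(d)] $\|\sup_x\tau K_\tau(x,B(0,r))\|_A\le Cr^2(L/r)^{1/2}$ for $1\le r\le L$.
\end{itemize}
\end{proposition}

\begin{proof}
We may assume $A$ large. We decrease $\delta$ from step to step, so that earlier steps are available with larger exponents.

\medskip\noindent{\it Step 0: chains.}
If $u\ge0$ is superharmonic in $B(z,3r)$ and $u\ge1$ on a path $\pi$ as above, then $u\ge e^{-h(z,r)}$ on $B(z,r)$. Hence, if $z_i-z_{i-1}\in2rU$ and $u\ge0$ is superharmonic in each $B(z_i,3r)$,
\begin{equation}\label{chain}
\min_{B(z_n,r)}u\ge\exp\Big(-\sum_{i=1}^nh(z_i,r)\Big)\min_{B(z_0,r)}u .
\end{equation}

\noindent{\it Step 1: moments of $h$.}
For $M<j\le2M$ let $\mathcal R_j$ be the ring of points of $r\Z^2$ at distance $jr$ from $0$. We claim that
\begin{equation}\label{ring}
h(0,Mr)\le\sum_{z\in\mathcal R_j}h(z,r).
\end{equation}
Take a path $\pi$ from $B(0,Mr)$, ended at its first exit from $B(0,2Mr)$, and put $u(y)=P_{y,\omega}[H_\pi<T_{B(0,3Mr)}]$. This function is superharmonic in $B(0,3Mr)$ and harmonic there off $\pi$. By the maximum principle, the component of $y$ in $\{u\ge u(y)\}$ contains $\pi$, so its diameter is at least $Mr$. Step 0 then shows that $u$ varies by a factor at most $e^{h(z,r)}$ on $B(z,r)$, for $z\in\mathcal R_j$. These boxes cover the circle $\{\dist(\cdot,0)=jr\}$. The circle contains a point of $\pi$. For each $x\in B(0,Mr)$ it also contains, by the minimum principle, a point where $u\le u(x)$. This proves \eqref{ring}.

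Let $\mathfrak m(r)=\E e^{ah(0,r)}$. Variables $h(z,r)$ at mutual distances at least $7r$ are independent. Splitting $r\Z^2$ into $49$ classes, H\"older's inequality gives $\E\exp(\frac a{49}\sum_{i\le n}h(z_i,r))\le\mathfrak m(r)^{n/49}$. Averaging \eqref{ring} over $98$ independent rings yields $\E e^{2ah(0,Mr)}\le\mathfrak m(r)^{32M}$. Therefore
$$
\mathfrak m(Mr)\le e^{aC_0}+\delta^{1/2}\mathfrak m(r)^{16M}.
$$
Since $h(0,1)$ is bounded, induction gives $\mathfrak m(r)\le2e^{aC_0}$ if $\delta$ is small in terms of $a$. This proves the second part of (a).

\medskip\noindent{\it Step 2: moments of $\xi$.}
The probability defining $\xi(z,r)$ is superharmonic off $B(z,2r)$ and equals $1$ off $B(z,10Mr)$. By \eqref{chain}, $\log\xi$ is at most a sum of $CM^2$ variables $h$, so $\|\xi\|_{4A}\le C$. Thus an event of probability $\delta$ contributes arbitrarily little to $\|\xi\|_{2A}$ when $\delta$ is small. In particular $\|\xi\|_{2A}\le\sqrt M$.

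\medskip\noindent{\it Step 3: moments of $W$.}
Let $z$ range over $r\Z^2\cap B(0,Mr)$ and write $W_z=W(z,r)$, $\xi_z=\xi(z,r)$. Counting excursions gives $W(0,Mr)\le M^{-2}\sum_zW_z\xi_z$. At most $441$ indices lie within distance $10r$ of a maximizer $z'$ of $W_z$, and for the others we use $W_z\le\sqrt{W_zW_{z'}}$. If $\mathcal B$ is the event that $(0,Mr)$ is not regular, we obtain
$$
W(0,Mr)\le C_0+441M^{-2}\max_zW_z\xi_z+\one_{\mathcal B}\sum_{\dist(z,z')>10r}\xi_z\sqrt{W_zW_{z'}} .
$$
Let $\mathcal O_r$ be generated by the environment outside $B(0,2r)$. Define the norm $\|Y\|_{(r)}=\|\E[|Y|^A\mid\mathcal O_r]\|_2^{1/A}$ and put $w(r)=\|W(0,r)\|_{(r)}\ge\|W(0,r)\|_A$.

The variable $\xi_z$ does not depend on $B(z,2r)$. Integrating $W_z^A$ over the environment in that box leaves a variable of $L^2$ norm $w(r)^A$ which is independent of $\mathcal O_{Mr}$. So conditional Cauchy--Schwarz gives $\|W_z\xi_z\|_{(Mr)}\le w(r)\|\xi\|_{2A}$. In the last sum, $W_z$, $W_{z'}$ and $\mathcal O_{Mr}$ are independent, so in the same way each term has norm at most $w(r)\|\xi_z\one_{\mathcal B}\|_{2A}$. The maximum over $z$ costs a factor $(9M^2)^{1/A}\le3M$. Hence
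$$
w(Mr)\le C_0+\big(1323M^{-1/2}+81M^4\max_z\|\xi_z\one_{\mathcal B}\|_{2A}\big)w(r)\le C_0+\tfrac12w(r).
$$
As $W(0,1)$ is bounded, (a) follows.

\medskip\noindent{\it Step 4: proof of (b).}
By Step 0 and the maximum principle, a nonnegative harmonic function in $B(x,3r)$ varies by a factor at most $e^{h(x,r)}$ on $B(x,r)$. Let $o_j$ be the supremum of the oscillation on $B(x,M^j)$ over all $u$ with $|u|+\tau|\cL u|\le1$ on $B(x,L/2)$. Compare $u$ with its harmonic extension in $B(x,3M^j)$. For $j\ge1$ and $M^{j+1}\le L/2$ this gives
$$
o_j\le\vartheta_jo_{j+1}+2\tau^{-1}M^{2j+2}W(x,M^{j+1}),
$$
where $-\log(1-\vartheta_j)$ is the sum \eqref{ring} over the ring of radius $2M^j$ around $x$. The $\vartheta_j$ are independent. For small $\delta$ we have $\|\vartheta_j\|_{2A}\le1-\frac12e^{-16MC_0}=:M^{-2\alpha}$, which defines $\alpha$. Iterating and using (a), we get $\|o_j\|_A\le C(M^j/L)^{2\alpha}$. Now take the maximum over a grid of $C(L/M^j)^2$ centers $x$, multiply by $(L/M^j)^\alpha$ and sum over $j$. The sum converges if $A\alpha>2$, which gives (b).

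\medskip\noindent{\it Step 5: proof of (c).}
Let $r_1$ be the largest scale not exceeding $L$. Slowness of the boxes $B(z,r_1)$, $z\in r_1\Z^2$, is a finitely dependent field. By counting self-avoiding paths of boxes, outside an event of probability $Ce^{-c\rho}$ every path from $B(0,L)$ to $B(0,\rho L)^c$ meets at least $c\rho$ slow boxes. On entering a slow box, the walk reaches time $\zeta$ before leaving $B(z,2r_1)$ with probability at least $c$. Meanwhile it meets boundedly many boxes. The strong Markov property gives (c).

\medskip\noindent{\it Step 6: proof of (d).}
It suffices to treat scales $r$. Let $n(r)$ be the largest expected number of excursions from $B(0,2r)$ to $B(0,5r)^c$ begun before $\zeta$. The quantity in (d) is at most $r^2W(0,r)n(r)$, and $n(r)\le\xi(0,r)n(Mr)$. The $\xi(0,M^j)$ with $j$ of a given parity are independent. By Step 2 and H\"older's inequality, it remains to bound the moments of $n(r_1)$.

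The function $P_{x,\omega}[\zeta<H_{B(0,2r_1)}]$ is superharmonic off $B(0,2r_1)$, and it is at least $c$ on the first slow box among $B(6jr_1e_1,r_1)$, $j\ge1$. The index of that box equals $j$ with probability at most $\delta^{j-1}$. In that case \eqref{chain} bounds $\log n(r_1)$ by $C$ plus a sum of $Cj$ variables $h$. Part (a) and Cauchy--Schwarz finish the proof.
\end{proof}

\subsection{Seed estimate}\label{s:seed}

For symmetric $D$ with $|D-I|\le1/5$, let $\Delta_D$ generate the walk which jumps by $\pm e_i$ at rate $D_{ii}-|D_{12}|$, by $\pm(e_1+e_2)$ at rate $D_{12}^+$, and by $\pm(e_1-e_2)$ at rate $D_{12}^-$. Fix a centered function $\sigma$ of one site with $|\sigma|\le1$, and let $\sigma_x=\sigma(\omega(x))$. For $\tau\ge16$ put $b_\tau(x)=E_{x,\omega}X_\zeta-x$ and
\begin{gather*}
v(\tau)=\frac{E_0X_\zeta}\tau,\qquad D(\tau)=\frac{E_0[X_\zeta X_\zeta^T]}{2\tau},\qquad \bar b(\tau)=\sqrt\tau\,v(\tau),\\
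g(\tau)=\tau^{-2}\sum_x\Cov(b_\tau(0),b_\tau(x)),\qquad m(\tau)=\tau^{-1}\sum_x\Cov(b_\tau(0),\sigma_x).
\end{gather*}
The matrix $g\ge0$ is the effective disorder. The vector $m$ is the response of $v$ to the reweighting by $\sigma$. Set
$$
Q_\tau=(1-\tau\Delta_{D(\tau)})^{-1},\qquad S_\tau=K_\tau-Q_\tau .
$$

When working at $\tau$ we take $\sqrt\tau$ as the unit of length and $\tau$ as the unit of time. Then $\int dx$ means $\tau^{-1}\sum_x$, and $\nabla$ denotes difference quotients. Let $|f|_z$ be the supremum norm plus the $\alpha$-H\"older seminorm of $f$ on $B(z,1)$, and let $\|f\|=\sup_z|f|_z$. For an operator $T$ put
$$
N(T;z)=\sup_{\|f\|\le1}|Tf|_z,\qquad N(T)=N(T;0).
$$

We choose a small $\nu>0$ depending on $\alpha$, then $p=500\nu^{-4}$, then a large $A$, then $\delta$ as in Propositions \ref{p:trap} and \ref{p:crit}. Finally $\epsilon$ and a parameter $\gamma$ are taken small enough, and $R=\gamma^{-\nu^4}$. Exponents denoted by $C$ are absolute, while multiplicative constants may depend on $\nu$ and $A$. We say that $\mathsf H(\tau,\gamma)$ holds if all scales up to $\sqrt\tau$ are $\delta$-regular and
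\begin{gather*}
|D-I|\le\tfrac1{10},\qquad |g|\le100\gamma,\qquad|\bar b|\le\gamma^{2/5},\\
\|N(S-\E S)\|_p\le R\sqrt\gamma,\qquad N(\E S)\le C_1|\bar b|+\gamma^{1-\nu^2},
\end{gather*}
where $C_1$ is a large absolute constant. The condition is preserved when $\gamma$ increases.

Assume $\mathsf H(\tau,\gamma)$. We first replace $S$ by a small operator of finite range. Define $S^z$ like $S$, but with both walks stopped on leaving $B(z,R)$, and let $N_z=N(S^z-\E S^z;z)$. The difference between a resolvent applied to $f$ and its stopped version solves the homogeneous equation in $B(z,R)$. So by Proposition \ref{p:trap}(b),(c), the variable $\max_{z\in B(0,1)}N(S-S^z;z)$ is smaller in $L^{A/2}$ than any power of $\gamma$. For $N_y^*=\max_{z\in B(y,1)}N_z$ it follows that
\begin{equation}\label{Nstar}
\|N_y^*\|_p\le CR\sqrt\gamma,\qquad\|N_y^*\|_A\le C,\qquad\PP[N_y^*>R^2\sqrt\gamma]\le\gamma^{400}.
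\end{equation}
Call $z$ \emph{bad} if $N_z>R^2\sqrt\gamma$. Let $\varphi$ be a Lipschitz probability density supported in $B(0,1/2)$, and define
$$
\tilde S=\int\varphi(\cdot-z)\big(S^z-\one_{\{z\text{ bad}\}}(S^z-\E S^z)\big)dz,\qquad \bar S=\E\tilde S,\qquad V=\tilde S-\bar S,\qquad b=Vx,
$$
where $x$ is the identity function. The operator $V$ is stationary and centered, and $\bar S$ is a convolution. Both annihilate constants. Their rows at $z$ have bounded total variation, are supported in $B(z,2R)$, and depend only on the environment in that box. Surely,
\begin{equation}\label{small}
\|V\|\le CR^2\sqrt\gamma,\qquad\|\bar S\|\le C(|\bar b|+\gamma^{1-\nu^2}),\qquad \|b\|\le R^C\sqrt\gamma .
\end{equation}
By \eqref{Nstar}, $\|N(S-\tilde S)\|_{10}\le\gamma^{10}$. The following lemma is stated in lattice units.

\begin{lemma}\label{l:diff}
Under $\mathsf H(\tau,\gamma)$ there is an event $\mathcal E$ of probability at least $1-\gamma^2$ with the following property. Take any sequence of laws, parameters, environments $\omega\in\mathcal E$, lengths $r\in[\sqrt\tau,\gamma^{-9/20}\sqrt\tau]$ and starting points $x$, such that $\gamma\to0$, $r\to\infty$, $D(\tau)\to D$, $rv(\tau)\to u$, and $x/r$ converges. Then $X_{r^2t}/r$ converges in $P_{x,\omega}$-law to $\mathrm{BM}(D,u)$.

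Consequently, for small $\gamma$ and $\epsilon$, all scales $r\le\min(\gamma^{-9/20}\sqrt\tau,\,c_1/|v(\tau)|)$ are $\delta$-regular.
\end{lemma}

\begin{proof}
In the units of $\tau$, let $\mathcal E$ be the event that $N(S-\tilde S;z)\le\gamma$ on $B(0,1/\gamma)$. Let $\rho=r/\sqrt\tau$. For $\phi\in C_c^\infty$ put $\phi_\rho=\phi(\cdot/\rho)$ and $f=(1-\Delta_{D(\tau)})\phi_\rho$. Then
$$
Kf=\phi_\rho+Sf,\qquad \cL Kf=\Delta_{D(\tau)}\phi_\rho+Sf .
$$
On $B(0,1/\gamma)$, Taylor's formula and \eqref{small} give $Sf=(\bar b+b)\cdot\nabla f+O(R^C\gamma^{2/5}\rho^{-2}+\gamma)$. Here $\rho\|b\|\to0$ and $\rho\bar b\to u$, and $\rho\to\infty$ unless $u=0$. So after rescaling by $\rho$, $Kf\to\phi$ and $\rho^2\cL Kf\to\nabla\cdot D\nabla\phi+u\cdot\nabla\phi$ uniformly on compact sets. This gives tightness of the walk stopped on leaving any fixed box, and identifies the limit through its martingale problem \cite[Sections 3.9 and 4.8]{EK86}.

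The last claim follows by contradiction. Along a sequence of nonregular $\omega\in\mathcal E$ with $\gamma,\epsilon\to0$, either $r$ stays bounded and the walk tends to the simple random walk, or the first claim applies along a subsequence with $|u|\le c_1$.
\end{proof}

For a function $f$ of $\tau$ define $\hat f(\tau)=\sum_ia_if(2^{-i}\tau)$, where
$$
\sum_ia_iz^i=\prod_{1\le j\le100\nu^{-3}}\Big(\frac{1-2^{-j}z}{1-2^{-j}}\Big)^3 .
$$
This operation fixes constants and changes $\log\tau$ by a constant. It annihilates $\tau^{-j}(\log\tau)^i$ for $0\le i\le2$ and $1\le j\le100\nu^{-3}$. Put $c_D=\log2/(8\pi\sqrt{\det D})$.

\begin{proposition}[Seed estimate]\label{p:seed}
Assume $\mathsf H(\tau,\gamma)$. Let $\tau'=\ell^2\tau$ with $\ell\asymp\gamma^{-\nu^3}$, and let primes denote quantities and norms at $\tau'$.

{\rm(i)} All scales up to $\sqrt{\tau'}$ are $\delta$-regular, and
\begin{gather*}
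\|N'(S'-\E S')\|_p\le\sqrt{R\gamma},\qquad N'(\E S')\le C_1|\bar b'|+\tfrac14\gamma^{1-\nu^2},\\
\sqrt{\tau'}\,|v'-v|\le\ell^C\gamma,\qquad|D'-D|\le\gamma^{3/4},\qquad|g'-g|\le\gamma^{5/4}.
\end{gather*}

{\rm(ii)} Suppose also that $|\bar b|\le5\gamma^{1-\nu^2}$ and that $\mathsf H(\tau_0,\gamma)$ holds for some $\tau_0\asymp\gamma^{2\nu}\tau$. Let $\mathfrak e=\gamma^{1/4}|m(\tau_0)|+\gamma^{1+3\nu^2}$. Then $|m'-m|\le\mathfrak e$, and
\begin{align}
\hat D(\tau')-\hat D(\tau'/2)&=O(\gamma^{5/4}),\label{flowD}\\
\hat g(\tau')-\hat g(\tau'/2)&=-c_D\big(3gD^{-1}g-\tr(D^{-1}g)\,g\big)+O(\gamma^{9/4}),\label{flowg}\\
\hat m(\tau')-\hat m(\tau'/2)&=-c_D\,gD^{-1}m+O(\gamma\mathfrak e).\label{flowm}
\end{align}
\end{proposition}

\begin{proof}
Steps 0 to 3 prove (i), and Steps 4 to 6 prove (ii). Steps 0 to 2 are also valid for $\ell\asymp\gamma^{-\nu}$, which is used in Step 4. We work in the units of $\tau$.

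\medskip\noindent{\it Step 0: the expansion.}
Lemma \ref{l:diff} gives regularity up to $\sqrt{\tau'}$, so Proposition \ref{p:trap} applies to $K'$. Let $\theta=\ell^{-2}$, $G=(\theta-\Delta_D)^{-1}$, and
$$
\cG=(1-(1-\theta)Q)^{-1}=I+(1-\theta)G,\qquad\cH=(1-\theta)\cG .
$$
Define $\cG^\omega$ and $\tilde\cG$ like $\cG$, with $K$ and $Q+\tilde S$ in place of $Q$. The resolvent identity gives $K'=\frac\theta{1-\theta}(\cG^\omega-I)$. Put
\begin{equation}\label{series}
\tilde K=\frac\theta{1-\theta}(\tilde\cG-I)=\theta G+\theta\cG\sum_{j\ge0}(\tilde S\cH)^j\tilde S\cG .
\end{equation}
The series converges by \eqref{small}, because $\cG$ is a positive convolution of mass $\ell^2$. The heat kernel $p_t$ of $\Delta_D$ satisfies, for $t\ge1$ and uniformly in the mesh,
$$
|\nabla^jp_t|\le C_jt^{-j/2}\pi_t,\qquad\pi_t(x):=t^{-1}e^{-|x|/\sqrt t},
$$
and $\int|\nabla^jp_t|\le C_jt^{-j/2}$ for all $t>0$.

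\medskip\noindent{\it Step 1: bad regions.}
We show that
\begin{equation}\label{bad}
\|N'(K'-\tilde K)\|_p\le R^C\ell^{\alpha-1/2}\sqrt\gamma,\qquad\|N'(K'-\tilde K)\|_{10}\le\gamma^{5}.
\end{equation}
Let $\|f\|'\le1$ and $\tilde f=\theta\tilde\cG f$. Then $(K'-\tilde K)f=\cG^\omega w$ with $w=(S-\tilde S)\tilde f$. Up to an error of norm $\ell^{-1}$, the function $\tilde f$ equals $\theta Gf$, whose gradient is $O(\ell^{-1})$. Hence the bad points of a box $B(y,1)$ contribute to $w$ a function of norm at most $CR\ell^{-1}N_y^*$, supported in $B(y,2)$.

Write $\cG^\omega w=w+(1-\theta)u$, where $u=\theta^{-1}K'w$ solves $\cL u=\theta u-w$. Part (d) of Proposition \ref{p:trap} at $\tau'$ bounds $u$ at the cost of a factor $\ell^{1/2}$. Part (b) at $\tau$ then bounds each $|u|_z$, and passing to the primed norm costs $C\ell^\alpha$. The contributions of $S-S^z$, and by (c) those from outside $B(0,R\ell)$, are smaller than any power of $\gamma$. Apart from them,
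$$
N'(K'-\tilde K)\le\mathcal C'\,R\,\ell^{\alpha-1/2}\,\mathcal N\max_yN_y^* .
$$
Here $y$ runs over a unit grid in $B(0,R\ell)$, $\mathcal N$ counts the $y$ with $N_y^*>R^2\sqrt\gamma$, and $\|\mathcal C'\|_{A/2}\le C(R\ell)^{4/A}\le R$.

The grid splits into $CR^2$ independent families, each with expected count at most $1$. Hence $\|\mathcal N\|_A\le CR^2$. Let $1/p'=1/p-3/A$. For large $A$, interpolation in \eqref{Nstar} gives $\|N_y^*\|_{p'}\le R^2\sqrt\gamma$, and the maximum over $y$ costs $C(R\ell)^{2/p'}\le R$. H\"older's inequality gives the first bound in \eqref{bad}. The second follows since $\PP[\mathcal N>0]\le\gamma^{399}$.

\medskip\noindent{\it Step 2: the fluctuation.}
The terms $j\ge1$ of \eqref{series} have total norm at most $\ell^C(\gamma+|\bar b|^2)\le\gamma^{3/4}$. It remains to bound $\theta\cG V\cG$. Let $a=\ell^{\alpha/4}$ and
$$
\cG^>=(1-\theta)\int_{a^2}^\infty e^{-\theta t}p_t\,dt,\qquad\cG^<=\cG-\cG^>,\qquad Z=\theta\cG^>V\cG^> .
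$$
The mass of $\cG^<$ is at most $2a^2$. If $\|f\|'\le1$, then on a box of radius $3R$ the functions $f$ and $\theta\cG f$ differ from constants by at most $CR\ell^{-\alpha}$ and $CR\ell^{-1}$ in norm. Also $\|\theta\cG^>w\|'\le C\sup|w|$. Therefore both $\theta\cG^<V\cG$ and $\theta\cG^>V\cG^<$ have $N'\le R^C\ell^{-\alpha/2}\sqrt\gamma$. With \eqref{bad} we get
\begin{equation}\label{lin}
\|N'(K'-\E K'-Z)\|_p\le R^C\ell^{-\alpha/2}\sqrt\gamma .
\end{equation}

For $t,s\ge a^2$ consider
$$
Y=\int p_t(x-z)\,\big(Vp_s(\cdot-y)\big)(z)\,dz,\qquad\Pi(z)=s^{-1/2}\pi_t(x-z)\pi_s(z-y).
$$
Cut the integral into squares of side about $a^{1/3}\gg R$. On each square the integrand is $b(z)$ times a constant vector of size $O(\Pi)$, plus a centered field of size $R^Ca^{-2/3}\sqrt\gamma\,\Pi$. Both fields have range of dependence $CR$. The integral of $b$ over a square has variance at most its area times $|g|+R^Ca^{-1/3}\gamma\le C\gamma$. So a square contributes a variable with variance at most $C\gamma$ times the integral of $\Pi^2$ over it. This variable is bounded by $R^Ca^{2/3}\sqrt\gamma\sup\Pi\le(\gamma\int\Pi^2)^{1/2}$, since $\int\Pi^2\ge ca^2\sup\Pi^2$. The squares form four independent families, so Bernstein's inequality gives $\|Y\|_p\le C(\gamma\int\Pi^2)^{1/2}$. Hence
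$$
\int\|Y\|_p\,dy\le C\sqrt\gamma\,s^{-1/2}(s\wedge t)^{-1/2}.
$$
The same bound holds for $\sqrt t\,\nabla_xY$. Integrate against $\theta e^{-\theta(t+s)}dt\,ds$. This shows that $\sup_{|f|\le1}(|Zf(x)|+\ell|\nabla Zf(x)|)$ has $L^p$ norm at most $C\sqrt\gamma\log\ell$. Morrey's inequality on $B(0,\ell)$ then gives $\|N'(Z)\|_p\le C\sqrt\gamma\log\ell$. With \eqref{lin} this proves the first bound in (i).

\medskip\noindent{\it Step 3: moments and the mean.}
For stationary fields write $[F,F']=\int\Cov(F(0),F'(x))\,dx$, and let $\tilde\sigma=\sqrt\tau\,\sigma$. If $F(0)$ and $F'(0)$ depend only on $B(0,\rho)$, then
\begin{equation}\label{bracket}
|[F,F']|\le C\rho^2\|F\|_2\|F'\|_2,\qquad|[F,\tilde\sigma]|\le C\rho\|F\|_2 .
\end{equation}
Keep the terms $j\le10$ of \eqref{series}. Their kernels, and their dependence on the environment, decay exponentially on the length $\ell$. By Proposition \ref{p:trap}(c) the same holds in mean for $K$ and $K'$. So when we apply these operators to polynomials or form brackets, we may cut off at distance $CR\ell$; the tails are summed by telescoping in $\rho$ with \eqref{bracket}. The resulting errors, and those from \eqref{bad} and from $S-\tilde S$, are $O(\gamma^3)$. We omit them from now on.

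With this convention $g=[b,b]$, $m=[b,\tilde\sigma]$, $\bar Sx=\bar b$ and $\bar S(xx^T)(0)=0$. Put $F=\sum_{j=0}^{10}(\tilde S\cH)^jb$. Applying \eqref{series} to $x$ and $xx^T$ gives
\begin{equation}\label{moments}
\begin{gathered}
\sqrt\tau\,(v'-v)=\E F,\qquad g'=[F,F],\qquad m'=[F,\tilde\sigma],\\
2(D'-D)=\sum_{j=1}^{10}\E\big[(\tilde S\cH)^j\tilde S(xx^T)\big](0).
\end{gathered}
\end{equation}
Expand $\tilde S=\bar S+V$ and note that a term with a single $V$ has mean zero. Then \eqref{small} and \eqref{bracket} give the bounds on $v'$ and $g'$, and $|D'-D|\le\ell^C(\gamma+|\bar b|^2)$.

Since $N'(Q'-\theta G)\le C|D'-D|$, the operator $\E S'$ equals $\bar S\theta\cG^2$ up to $\ell^C(\gamma+|\bar b|^2)$. We have $\theta\cG^2=\theta+2(1-\theta)\theta G+(1-\theta)^2\theta G^2$. The first two terms contribute at most $R^C\ell^{\alpha-1}\|\bar S\|$. For $w=\theta G^2f$ we have $|\nabla^jw|\le C\ell^{2-j}$ when $j\le3$. On quadratic polynomials $\bar S$ acts as $\bar b\cdot\nabla$, with centered differences. Thus $\|\bar Sw\|'\le C\ell|\bar b|+R^C\ell^{\alpha-1}\|\bar S\|$, where the first constant is absolute. As $\ell\bar b=\bar b'+O(\ell^C\gamma)$, part (i) follows if $C_1$ is large.

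\medskip\noindent{\it Step 4: correlations with $\sigma$.}
Assume the hypotheses of (ii). Let $\rho=CR\ell$ and $N_\rho=\max_{z\in B(0,\rho)}N(\cdot\,;z)$. Let $\Phi$ be an $n$-linear form on operators, $2\le n\le4$, of norm at most $1$ for $N_\rho$, and write $\Phi(V)=\Phi(V,\dots,V)$. We claim that
\begin{equation}\label{stein}
|[\Phi(V),\tilde\sigma]|\le\ell^C\gamma^{(n-1)/2}\big(|m(\tau_0)|+\gamma^{1/2+\alpha\nu/3}\big).
\end{equation}
The bracket equals $\E[\Phi(V)\Sigma]$, where $\Sigma=\int_{B(0,2\rho)}\tilde\sigma$. Apply Steps 0 to 2 from $\tau_0$ to $\tau$, and mark the objects so obtained with the index $0$. Thus $\ell_0\asymp\gamma^{-\nu}$ and $Z_0=\theta_0\cG_0^>V_0\cG_0^>$. By \eqref{lin} we may replace $V$ by $Z_0$ within the error allowed in \eqref{stein}. Also $\|N_\rho(Z_0)\|_{10}\le\ell^C\sqrt\gamma$.

Now use the units of $\tau_0$, and split $\Sigma$ over unit cells $y$. There are at most $\ell^C\ell_0^2$ pieces $\Sigma_y$, and $\|\Sigma_y\|_2\le C/\ell_0$. For $i=1,2$ let $Z_y^i$ be the part of $Z_0$ coming from the rows of $V_0$ in $B(y,10iR)$. For $|f|\le1$ the gradient of $\theta_0\cG_0^>f$ is $O(1/\ell_0)$, and the kernel of $\cG_0^>$ and its gradient are $O(\log\ell_0)$. So $N_\rho(Z_y^i)\le R^C\sqrt\gamma\,\ell_0^{-3/4}$ surely. Moreover $Z_0-Z_y^1$ is independent of $\Sigma_y$, and $Z_0-Z_y^2$ is independent of $(\Sigma_y,Z_y^1)$. Taylor's formula gives
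$$
\E[\Sigma_y\Phi(Z_0)]=\E\big[\Sigma_y(\Phi(Z_0)-\Phi(Z_0-Z_y^1))\big]=\E[d\Phi(Z_0)]\,\E[\Sigma_yZ_0]+O(\ell^C\gamma^{n/2}\ell_0^{-5/2}).
$$
The errors sum to $\ell^C\gamma^{n/2}\ell_0^{-1/2}$.

It remains to bound $N_\rho$ of $\E[\Sigma Z_0]=\theta_0\cG_0^>\E[\Sigma V_0]\cG_0^>$. The operator $\E[\Sigma V_0]$ is local, annihilates constants, and has norm at most $R^C\sqrt\gamma/\ell_0$. Its rows near or beyond the boundary of the box defining $\Sigma$ are negligible, by the decay of $\cG_0^>$. The other rows have first moment $m(\tau_0)/\ell_0$. For $|f|\le1$ the second derivatives of $\theta_0\cG_0^>f$ are $O(\ell_0^{-2}\log\ell_0)$. Hence $N_\rho(\E[\Sigma Z_0])\le C|m(\tau_0)|+R^C\sqrt\gamma\,\ell_0^{-1/2}$, which proves \eqref{stein}.

\medskip\noindent{\it Step 5: reduction to the main terms.}
Now $\|\bar S\|\le C\gamma^{1-\nu^2}$. A term of $F$ that begins with $\bar S$ has zero bracket with every field, since $\bar S$ is a convolution of mass zero. Put $F_2=V\cH b$ and $F_3=V\cH V\cH b$. From \eqref{moments},
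\begin{align*}
2D'&=2D+\E[V\cH V(xx^T)](0)+O(\gamma^{5/4}),\\
g'&=g+[b,F_2]+[F_2,b]+[F_2,F_2]+[b,F_3]+[F_3,b]+O(\gamma^{9/4}),\\
m'&=m+[F_2,\tilde\sigma]+[F_3,\tilde\sigma]+O(\gamma\mathfrak e).
\end{align*}
All omitted terms are bounded by \eqref{small} and \eqref{bracket}, except the brackets of $V\cH\bar S\cH b$ and $(V\cH)^3b$ with $\tilde\sigma$. After cutoffs are inserted, these are forms in $V$ of degrees $2$ and $4$, with norms $\ell^C\gamma^{1-\nu^2}$ and $\ell^C$. So \eqref{stein} bounds them by $\gamma\mathfrak e$, as $\nu^2\ll\alpha\nu$. Applying \eqref{stein} to $F_2$ and \eqref{bracket} to $F_3$ also gives $|m'-m|\le\mathfrak e$.

We next record how the main terms depend on $\theta$. Fourier inversion gives, for $t\ge1$ and uniformly in the mesh,
$$
p_t(w)=\sum_{j=1}^nq_j(w)t^{-j}+O\big((1+|w|)^{2n}t^{-n-1}\big).
$$
Here $q_1$ is constant, and $q_2$ is a constant minus $P(w)/(16\pi\sqrt{\det D})$, where $P(w)=w\cdot D^{-1}w$. Take $n=\lceil10\nu^{-3}\rceil$ and insert this into $G=\int e^{-\theta t}p_t\,dt$ and $G^2=\int te^{-\theta t}p_t\,dt$. For $j\ge1$, the integral $\int_1^\infty e^{-\theta t}t^{-j}dt$ is an entire function of $\theta$ plus a multiple of $\theta^{j-1}\log\theta$. The remainder and the range $t\le1$ have Taylor expansions in $\theta$ with error $R^{Cn}\theta^{n-2}\le\gamma^5$. Thus on $B(0,CR)$, up to functions constant in $w$ and an error $O(\gamma^4)$ in $L^1$,
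\begin{equation}\label{kernels}
\cH(w)=A_0(w)+\cdots,\qquad\cH^2(w)=B_0(w)+\frac{P(w)\log\theta}{16\pi\sqrt{\det D}}+\cdots .
\end{equation}
The kernels $A_0,B_0$ do not depend on $\theta$. The dots are combinations of $\theta^j$ and $\theta^j\log\theta$, $1\le j\le n+4$, with coefficients independent of $\theta$. The operation $f\mapsto\hat f$ annihilates these terms and their pairwise products.

\medskip\noindent{\it Step 6: the one-loop coefficients.}
Write $\cH=\int\cH(u)\sh_u\,du$, where $\sh_uf=f(\cdot-u)$, and expand the main terms into cumulants. Every function $\psi$ below is bounded by $R^C$.

A term in which all factors belong to one cumulant has the form $\int\cH(u)\psi(u)\,du$ or $\iint\cH(u)\cH(w)\psi(u,w)\,du\,dw$. By finite range of dependence, $\psi$ is supported where its arguments are $O(R)$. Its integral in each variable vanishes, because after integrating over a translation the preceding $V$ acts on a constant. By \eqref{kernels} such terms do not contribute to the left sides of \eqref{flowD}--\eqref{flowm}. This proves \eqref{flowD}, and it leaves only the pairings of four factors.

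Let $c_k(z,t)=\E[V(0,z)b_k(t)]$. Then $\sum_zc_k(z,t)=0$ and $\int\sum_zz_ic_k(z,t)\,dt=g_{ik}$. The bracket $[V\sh_ub_k,V\sh_wb_l]$ has the two pairings
\begin{align*}
\psi_1(u-w)&=\int\sum_{z,z'}\E[V(0,z)V(x,x+z')]\ \E[b_k(z-u)b_l(x+z'-w)]\,dx,\\
\psi_2(u+w)&=\int\sum_{z,z'}c_l(z,x+z'-w)\,c_k(z',z-u-x)\,dx .
\end{align*}
In $[V\sh_uV\sh_wb_k,b_l]$, the pairings which join the second $V$ to the first $V$ or to $b_k$ vanish, again since $V1=0$. The third one is
$$
\psi_3(u+w)=\int\sum_{z,z'}c_k(z,z+z'-u-w)\,c_l(z',x-z+u)\,dx .
$$
Each $\psi_i$ is supported in $B(0,CR)$ and contributes $\int\cH^2\psi_i$.

To integrate $\psi_i$ against a polynomial, take as variables the separations within the two pairs. The argument of $\psi_i$ is then $z-z'$ for $i=1$, and $z+z'$ for $i=2,3$, plus a combination of these separations. Only monomials containing both $z$ and $z'$ survive the sums. Hence $\int\psi_i=0$, and
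$$
\int P\psi_1=-2\tr(D^{-1}g)g_{kl},\qquad\int P\psi_2=\int P\psi_3=2(gD^{-1}g)_{kl}.
$$
The pairing $\psi_3$ occurs twice in $g'$. With $\tilde\sigma$ in place of $b_l$ it gives $2(gD^{-1}m)_k$, and it occurs once in $m'$. Doubling $\tau'$ decreases $\log\theta$ by $\log2$. So \eqref{kernels} yields \eqref{flowg} and \eqref{flowm}.
\end{proof}

\subsection{Recursion}\label{s:rec}

We return to lattice units. Let $\tau_k=2^k$ for $k\ge4$, and write $v_k=v(\tau_k)$, and likewise for the other quantities. Define
$$
\gamma_k=\frac1{k+\gamma_0^{-1}},\qquad\gamma_0^{1+\nu^2}=\epsilon^2,\qquad s_k=\gamma_k^{1-\nu^2}\tau_k^{-1/2},
$$
$$
k^*=\inf\{k:|v_k|>5s_k\},\qquad k^{**}=\inf\{k:|\bar b_k|\ge\gamma_k^{9/20}\}.
$$
At $k^*$ the mean drift exceeds all corrections that later scales can make to it. At $k^{**}$ it also exceeds the fluctuations of the drift. In this subsection and in Section \ref{s:final}, $o(1)$ tends to zero with the relevant $\gamma_k$, uniformly in the law. So it is small for all $k$ when $\epsilon$ is small, and it vanishes as $k\to\infty$.

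\begin{lemma}\label{l:rec}
Let $\epsilon$ be small and $\mu\in\mathcal M_\epsilon$. For $4\le k\le k^{**}$, condition $\mathsf H(\tau_k,\gamma_k)$ holds, and
\begin{equation}\label{vinc}
v_4=4\bar d+o(s_4),\qquad v_k-v_{k-1}=o(s_k)\quad(k>4).
\end{equation}
If $k^*=\infty$, then $D_k$ converges. If $k^*<\infty$, then $k^{**}<\infty$ and $v_{k^{**}}=v_{k^*}+o(|v_{k^*}|)$.
\end{lemma}

\begin{proof}
Let $k_1=\lfloor3\nu\log_2(1/\gamma_0)\rfloor$. For $k\le k_1$ we expand directly around $\E\cL=\Delta_{D_*}+4\bar d\cdot\nabla$, where $D_*=I+O(\epsilon)$. The perturbation is centered and has norm $O(\epsilon)$ on bounded functions. With $\bar K=(1-\tau\E\cL)^{-1}$, the resolvent identity gives
$$
K=\bar K+O(\epsilon\tau),\qquad \E K=\bar K+O(\epsilon^2\tau^2),\qquad b_\tau=4\tau Kd=4\tau\bar Kd+O(\epsilon^2\tau^2).
$$
The number of jumps before $\zeta$ is geometric, so we may cut off at distance $C\tau\log(1/\epsilon)$. Put $\Lambda=(\tau\log(1/\epsilon))^C$. We obtain
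\begin{equation}\label{init}
\begin{gathered}
v=4\bar d+O(\epsilon^2\Lambda),\qquad D=D_*+O(\epsilon^2\Lambda),\\
g=16\Gamma+O(\epsilon^3\Lambda),\qquad m=4\Cov(d,\sigma)+O(\epsilon^2\Lambda),\\
N(S-\E S)\le\epsilon\Lambda,\qquad N(\E S)\le C_1|\bar b|+\epsilon^2\Lambda .
\end{gathered}
\end{equation}
The scale $1$ is regular for small $\epsilon$. So $\mathsf H(\tau_4,\gamma_4)$ holds, and Lemma \ref{l:diff} gives regularity up to $\sqrt{\tau_{k_1}}$. Thus \eqref{init} proves $\mathsf H(\tau_k,\gamma_k)$ and \eqref{vinc} as long as $\tau_k\le\gamma_0^{-3\nu^3}$.

For larger $k\le k^{**}$ we use induction. Apply Proposition \ref{p:seed}(i) with $\gamma=2\gamma_k$ and $\tau=\tau_{k-n}$, where $n=\lceil2\nu^3\log_2(1/\gamma_k)\rceil$, to $\tau'=\tau_k$ and to $\tau'=\tau_{k-1}$. This gives \eqref{vinc} and all of $\mathsf H(\tau_k,\gamma_k)$ except the bounds on $D_k$ and $g_k$. For $k\le k_1$ these follow from \eqref{init}.

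For $k_1<k\le k^*$, part (ii) applies as well. By (i), $\hat D_k=D_k+O(\gamma_k^{3/4})$ and $\hat g_k=g_k+O(\gamma_k^{5/4})$. Summing \eqref{flowD} gives $D_k=I+o(1)$, and convergence if $k^*=\infty$. Put
$$
y_k=c_{\hat D_k}\hat D_k^{-1/2}\hat g_k\hat D_k^{-1/2}/\gamma_k .
$$
Since $\gamma_{k-1}/\gamma_k=1+\gamma_{k-1}$, equation \eqref{flowg} becomes, with $y=y_{k-1}$ and $\gamma=\gamma_{k-1}$,
$$
y_k=y+\gamma\big(y-3y^2+(\tr y)y+O(\gamma^{1/4})\big).
$$
Let $y^+\ge y^-\ge-C\gamma^{1/4}$ be the eigenvalues of $y$. Then
\begin{equation}\label{logistic}
\begin{aligned}
y_k^+&\le y^++\gamma\big(y^+(1-y^+)+C\gamma^{1/4}\big),\\
y_k^-&\ge y^-+\gamma\big(y^-(1-y^-)-C\gamma^{1/4}\big).
\end{aligned}
\end{equation}
Since $y_{k_1}=o(1)$, the first inequality gives by induction
\begin{equation}\label{yup}
y_k^+\le1+\gamma_k^{1/5}.
\end{equation}
As $8\pi/\log2<37$, this implies $|g_k|\le50\gamma_k$.

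Finally let $k^*<k\le k^{**}$. The $s_k$ decrease geometrically, so \eqref{vinc} gives $v_k=v_{k^*}+o(|v_{k^*}|)$. Hence $|\bar b_k|$ grows geometrically, and $k-k^*\le2\log_2(1/\gamma_{k^*})$. So a bounded number of applications of (i) connects $k$ to an index at most $\max(k^*,k_1)$. They change $D$ by $O(\gamma_k^{3/4})$ and $g$ by $O(\gamma_k^{5/4})$. This closes the induction and shows that $k^{**}<\infty$.
\end{proof}

\begin{lemma}\label{l:resp}
Assume \eqref{nondeg} with $\epsilon$ small, and let $J_k(\lambda)$ be the Jacobian matrix of $\lambda\mapsto v_k$ under $\mu_\lambda$. Then $J_4=4I+o(1)$. For $4<k\le k^*(\lambda)$ and unit vectors $a$,
\begin{equation}\label{J}
|J_ka|\ge\gamma_k,\qquad|(J_k-J_{k-1})a|\le\gamma_k^{2\nu^2}|J_{k-1}a| .
\end{equation}
For $4\le k\le k^*(\lambda)$ we have $|\partial_\lambda J_k|\le\gamma_k^{-2}\sqrt{\tau_k}$. If $k^*(\lambda)=\infty$, then $kJ_k$ converges to an invertible matrix.
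\end{lemma}

\begin{proof}
Let $\sigma=c\epsilon\,\partial_a\log(d\mu_\lambda/d\mu)$, where $c=c(\chi)$ is so small that $|\sigma|\le1$. Differentiating the product measure gives $m_k=c\epsilon J_ka$. Since $\mu_\lambda$ is affine in $\lambda$, a function $f$ of $n$ sites satisfies
$$
(c\epsilon)^2|\partial_a^2\E f|=\Big|\E\Big[f\sum_{x\ne y}\sigma_x\sigma_y\Big]\Big|\le2n\|f\|_2 .
$$
Write $b_\tau(0)/\tau$ as a telescoping sum over the walks stopped at distances $\rho\sqrt\tau$, $\rho\ge1$. Proposition \ref{p:trap}(c) then gives the bound on $\partial_\lambda J_k$.

We prove by induction that $|m_k|\ge\gamma_k$ and $|m_k-m_{k-1}|\le\gamma_k^{2\nu^2}|m_{k-1}|$. For $k\le k_1$ this follows from \eqref{init}, which gives $J_k=4I+O(\gamma_0^{1/5})$. For $k>k_1$, the induction hypothesis shows that the preceding $C\log(1/\gamma_k)$ values of $m$ agree up to a relative error $\gamma_k^{\nu^2}$. So $\mathfrak e\le C\gamma_k^{3\nu^2}|m_{k-1}|$, and Proposition \ref{p:seed}(ii) gives the second inequality. For $z_k=\hat D_k^{-1/2}\hat m_k/\gamma_k$, equation \eqref{flowm} reads
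\begin{equation}\label{zflow}
z_k=z_{k-1}+\gamma_{k-1}(I-y_{k-1})z_{k-1}+O\big(\gamma_k^{1+\nu^2}|z_{k-1}|\big).
\end{equation}
By \eqref{yup}, $|z_k|\ge(1-C\gamma_k^{1+\nu^2})|z_{k-1}|$. Thus $|z_k|\ge|z_{k_1}|/2$, which is of order $\epsilon/\gamma_0\gg1$. This proves the first inequality, and \eqref{J} follows.

Suppose $k^*=\infty$. By \eqref{nondeg} and \eqref{init}, $y_{k_1}^-\ge c\gamma_0^{\nu^2}\gg\gamma_0^{1/4}$. By \eqref{logistic}, $y_k^-$ then increases until it exceeds $3/4$, since $\sum\gamma_k=\infty$. From that time on it stays above $1/2$, and the same inequality gives $1-y_k^-\le C(\epsilon)\gamma_k^{1/5}$. With \eqref{yup} we get $\sum\gamma_k|I-y_k|<\infty$. So by \eqref{zflow}, $z_k$ has a nonzero limit for each $a$. This proves the last claim.
\end{proof}

\subsection{A scale-free criterion for $(T)$}\label{s:crit}

The next proposition uses only Section \ref{s:trap}. It requires no rate of convergence.

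\begin{proposition}\label{p:crit}
There is $\delta>0$ with the following property. Consider laws $\mu_n\in\mathcal M_{1/8}$ and scales $r_n\to\infty$ such that all scales up to $Mr_n$ are $\delta$-regular. Suppose that for environments in events of probability tending to $1$, and for starting points $x_n$ with $x_n/r_n$ convergent, $X_{r_n^2t}/r_n$ converges in quenched law to $\mathrm{BM}(D,u)$, where $D>0$ and $u\ne0$. Then $\mu_n$ satisfies $(T)$ for large $n$, and its velocity is $(u+o(1))/r_n$.
\end{proposition}

\begin{proof}
Take $r_n$ and $r_n^2$ as units, and write $h(z)$ for the crossing variable $h$ at scale $r_n$. By a lattice symmetry we may assume $u_1>0$. Constants may depend on $D$ and $u$.

\medskip\noindent{\it Step 1: renormalization.}
Let $L_{j+1}=n_jL_j$ with $n_j=(j+j_0)^2$. We take first $j_0$, then the integer $L_0$, then $n$ large. A \emph{$j$-step} runs the walk until it is at distance $L_j$ from where the step began. Let $t=u_1/(2D_{11})$. Call $x$ \emph{$j$-good} if the endpoint $Y$ of a $j$-step from $x$ satisfies
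$$
E_{x,\omega}e^{-t(Y-x)\cdot e_1}\le e^{-\kappa_jL_j},
$$
where $\kappa_{j+1}=\kappa_j-C/n_j\ge\kappa_0/2$. For $\mathrm{BM}(D,u)$, the process $\exp(-tX_s\cdot e_1+t^2D_{11}s)$ is a martingale. Under the measure tilted by it, a step takes less than $cL_0$ time with exponentially small probability. So for $j=0$ the left side is at most $e^{-2\kappa_0L_0}$ in the limit, with $\kappa_0>0$ independent of $L_0$. Let $q_j$ be the probability that $B(0,L_j)$ contains a point which is not $j$-good. Then $q_0\to0$ as $n\to\infty$.

Write $L=L_j$. Suppose that all points of $B(0,2L_{j+1})$ outside some box $\mathcal D=B(y,5L)$ are $j$-good. Suppose also that $\sum h\le C'L$ along every horizontal or vertical chain of length at most $CL$ in $B(0,3L_{j+1})$. By independence and Proposition \ref{p:trap}(a), these assumptions fail with probability at most $Cn_j^4q_j^2+L_{j+1}^Ce^{-L_j}$. We show that they make every $x\in B(0,L_{j+1})$ a $(j+1)$-good point.

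Let $\Lambda=\{\dist(\cdot,x)<L_{j+1}\}$, $\phi(z)=E_{z,\omega}\exp(-tX_{T_\Lambda}\cdot e_1)$ and $\Phi=\max_{\mathcal D}\phi$. From $z$, perform $j$-steps $Y_0,Y_1,\dots$ until $T_\Lambda$ has occurred or $Y_i\in\mathcal D$. Until then $\exp(-tY_i\cdot e_1+\kappa_jLi)$ is a supermartingale. Therefore
\begin{equation}\label{msa}
\phi(z)\le\Phi\min\big(1,e^{t(y_1-z_1)-\kappa_j\dist(z,y)+CL}\big)+e^{-tz_1-\kappa_j\dist(z,\Lambda^c)+CL}.
\end{equation}
Choose $C_2$ so that the minimum is at most $1/2$ within distance $L$ of $y+C_2Le_1$. Let $\Psi$ be the maximum of the last term on $B(y,2C_2L)$. In the interior of that box the function $\min(\Phi+\Psi-\phi,\Phi/2)$ is nonnegative and superharmonic, since outside $\Lambda$ it takes its largest value $\Phi/2$. It equals $\Phi/2$ near $y+C_2Le_1$, and it is at most $\Psi$ at some point of $\mathcal D$. By \eqref{chain}, $\Phi\le e^{CL}\Psi$. Insert this into \eqref{msa} at $z=x$, and use $\dist(x,y)+\dist(y,\Lambda^c)\ge L_{j+1}$. We get $e^{tx_1}\phi(x)\le e^{CL-\kappa_jL_{j+1}}$, as required.

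Thus $q_{j+1}\le Cn_j^4q_j^2+L_{j+1}^Ce^{-L_j}$, and by induction
\begin{equation}\label{qj}
q_j\le\exp\big(-(2^j+j+2)\sqrt{L_0}\big).
\end{equation}

\noindent{\it Step 2: condition $(T)$.}
A $j$-step from a $j$-good point advances by at least $cL_j$ in direction $e_1$, except with probability $e^{-cL_j}$. Given a large $L$, choose $j$ with $L_j\le\sqrt L<L_{j+1}$. Since $\log L_j=O(j\log j)$, both $q_j$ and $e^{-cL_j}$ decay faster than every power of $L$. So outside an event of such small annealed probability, the first $L$ of the $j$-steps all advance by $cL_j$. For $l$ close to $e_1$ they then advance by $cL_j/2$ in direction $l$, and $X\cdot l$ exceeds $L$ without going below $-2L_j$. Now (F1) gives $(T)$.

\medskip\noindent{\it Step 3: escape probabilities.}
Fix a large $C_3$. For $x$ with $x_1=0$, consider the probability of reaching $\{y_1=L_j\}$ before leaving $\{y_1>-5,\ |y_2-x_2|\le C_3L_j\}$. Let $1/F_j$ be its minimum over $|x_2|\le1$. Let $\mathcal B_j$ be the event that $B(0,2C_3L_{j+1})$ contains a point which is not $j$-good. By the advance estimate of Step 2,
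\begin{equation}\label{Fgood}
F_{j+1}\le(1+2^{-j})F_j\qquad\text{outside }\mathcal B_j .
\end{equation}
We claim that $\sup_j\|F_j\|_4\le C$. Let $\mathcal S_a$ denote the environment in the strip $\{a-5<y_1<a\}$, and put
$$
\mathcal Z_j(\beta)=\big\|\E[F_j^\beta\mid\mathcal S_0,\mathcal S_{L_j}]\big\|_2 .
$$
By the strong Markov property, $F_{j+1}$ is at most a product of $n_j$ factors, one for each slab of width $L_j$. Each factor is a maximum of $CL_{j+1}$ translates of $F_j$. Given the strips $\mathcal S_{iL_j}$, the factors are independent. The conditional $\beta$-th moment of a factor is a kernel in the two adjacent strips, of Hilbert--Schmidt norm at most $CL_{j+1}\mathcal Z_j(\beta)$. Integrating out the intermediate strips composes these kernels, so
$$
\mathcal Z_{j+1}(\beta)\le(CL_{j+1}\mathcal Z_j(\beta))^{n_j}.
$$
Let $\beta_j=4+1/(j+1)$ and $\mathcal Z_j=\mathcal Z_j(\beta_j)$. Using \eqref{Fgood} outside $\mathcal B_j$ and H\"older's inequality on $\mathcal B_j$, we obtain
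$$
\mathcal Z_{j+1}\le(1+2^{-j})^5\mathcal Z_j+(CL_{j+1}\mathcal Z_j)^{n_j}(Cn_j^2q_j)^{c/(j+1)^2}.
$$
With probability tending to $1$, $F_0$ is bounded by a constant independent of $L_0$. By \eqref{chain} and Proposition \ref{p:trap}(a), $F_0$ is bounded in $L^{20}$ uniformly in $n$. Hence $\mathcal Z_0\le C$ for large $n$. If $L_0$ is large, \eqref{qj} shows inductively that the last term is at most $2^{-j}$. This proves the claim.

By \eqref{Fgood}, with $\mathcal B_{-1}$ the sure event,
\begin{equation}\label{Finf}
F_\infty:=\sup_jF_j\le C\sum_{j\ge0}F_j\one_{\mathcal B_{j-1}} .
\end{equation}
From now on constants may depend on $L_0$.

\medskip\noindent{\it Step 4: the velocity.}
Let $t_0=0$, let $t_{i+1}$ be the first time after $t_i$ at which the walk is at distance $7$ from $Y_i:=X_{t_i}$, and let $[Y_i]$ be a nearest point of $\Z^2$. The probability of never hitting $B(z,2)$ is superharmonic off that box. On the segment $z+\{8\}\times[-1,1]$ it is at least $1/F_\infty$, suitably translated. By Step 0 of Proposition \ref{p:trap}, at distances $6$ to $8$ from $z$ it is at least $e^{-H}/F_\infty$, where $H$ is the sum of $h$ over $\Z^2\cap B(z,10)$. So once $B(z,1)$ is reached, the expected number of $i$ with $[Y_i]=z$ is at most $e^HF_\infty$.

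Let $f(z)\ge0$ be a stationary field, with $f(z)$ depending only on $B(z,5M)$. The $j$-th term of \eqref{Finf}, multiplied by $f(z)e^H$, depends only on $B(z,CL_j)$. It is independent of the quenched probability of entering that box by time $t_N$. These probabilities sum over $z$ to at most $CL_j^2N$. H\"older's inequality and \eqref{qj} therefore give
\begin{equation}\label{occ}
E_0\sum_{i<N}f([Y_i])\le CN\|f\|_4\sum_jL_j^2\,\PP[\mathcal B_{j-1}]^{1/4}\le CN\|f\|_4 .
\end{equation}

Let $\bar t$ be the mean of $t_1$ under $\mathrm{BM}(D,u)$, so that the mean displacement is $u\bar t$. Take
$$
f(z)=\max_{x\in B(z,1)}\big(|E_{x,\omega}Y_1-x-u\bar t|+|E_{x,\omega}t_1-\bar t|\big).
$$
This tends to $0$ in probability. It is at most $C(1+W)$, with $W$ taken at scale $Mr_n$, so $\|f\|_4\to0$. Also $E_{x,\omega}t_1^2\le CW^2$. So \eqref{occ} bounds the variances of the martingale parts of $Y_N$ and $t_N$ by $CN$, and it gives
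$$
\limsup_{N\to\infty}E_0\big[|Y_N/N-u\bar t|+|t_N/N-\bar t|\big]\le C\|f\|_4 .
$$
By (F2), $Y_N/t_N$ converges a.s.\ to the deterministic velocity. This velocity therefore tends to $u$.
\end{proof}

\subsection{Final step in the proof of Theorems \ref{t:dich} and \ref{t:thr}}\label{s:final}

\begin{proof}[Proof of Theorem \ref{t:dich}]
Suppose that $k^*=\infty$. Apply Lemma \ref{l:diff} with $\tau=\tau_k$ and $r=\sqrt{\tau_k}$. Since $\sum\gamma_k^2<\infty$, almost every $\omega$ lies in the event $\mathcal E$ for all large $k$. Also $D_k$ converges to some $D$, and $\bar b_k\to0$. So the rescaled walk converges to $\mathrm{BM}(D,0)$ along the sequence $\tau_k$. As $\tau_{k+1}/\tau_k$ is bounded, Brownian scaling gives convergence along all scales. This is (ii). By \eqref{vinc}, $|\bar d|\le Cs_4\le\epsilon^{7/4}$.

Suppose that $k^*<\infty$. We claim that $(T)$ holds and that the velocity satisfies
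\begin{equation}\label{vel}
v=v_{k^*}+o(|v_{k^*}|).
\end{equation}
It suffices to verify this eventually along a subsequence of any sequence of laws with $\gamma_{k^*}\to0$. Let $k=k^{**}$, and let $r$ be the largest scale with $Mr|v_k|\le c_1$. Since $\gamma_k^{9/20}\le|\bar b_k|\le\gamma_k^{2/5}$, Lemma \ref{l:diff} applies to $r$ and shows that all scales up to $Mr$ are $\delta$-regular. Along a subsequence $D_k$ converges and $rv_k\to u\ne0$. Proposition \ref{p:crit} and Lemma \ref{l:rec} prove the claim. By (F2), the two cases exclude each other.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:thr}]
For $1\le a\le5$ consider the compact sets
$$
\Omega_k(a)=\{\lambda:|v_j(\lambda)|\le as_j\text{ for }4\le j\le k\}.
$$
By \eqref{vinc} they lie in the interior of the disc $|\lambda|\le\epsilon^{3/2}$. If $\lambda\in\Omega_k(5)$, then $|v_j|\le|v_k|+o(s_j)$ for $j\le k$. So all constraints with $j<k$ are strict. Also $k^*(\lambda)=\infty$ implies $v_j(\lambda)=o(s_j)$ for all $j$. By the preceding proof, $(T)$ fails exactly on $\bigcap_k\Omega_k(1)$.

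Fix $\lambda\in\Omega_k(1)$ and let $E_k(\lambda)=\{\lambda':|J_k(\lambda)(\lambda'-\lambda)|\le3s_k\}$. We claim that $E_k(\lambda)\subset\Omega_k(5)$ and
\begin{equation}\label{affine}
v_k(\lambda')=v_k(\lambda)+J_k(\lambda)(\lambda'-\lambda)+o(s_k)\qquad\text{for }\lambda'\in E_k(\lambda).
\end{equation}
Move from $\lambda$ along a segment in $E_k(\lambda)$, for as long as it stays in $\Omega_k(5)$. By \eqref{J} its length is at most $3\gamma_k^{-1}\tau_k^{-1/2}$. Let $j=\max(4,\,k-\lceil20\log_2(1/\gamma_k)\rceil)$. By \eqref{J}, $J_k=(I+o(1))J_j$ on the segment. If $j=4$, then $J_j=4I+o(1)$. Otherwise Lemma \ref{l:resp} shows that $J_j$ varies by at most $3\gamma_k^7$ on the segment, while $|J_j^{-1}|\le\gamma_k^{-1}$. In both cases $J_k(\lambda')=(I+o(1))J_k(\lambda)$, and integration gives \eqref{affine}. In particular $|v_k|\le(4+o(1))s_k$, so the segment never leaves $\Omega_k(5)$. The claim follows.

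By \eqref{vinc}, $0\in\Omega_4(1)$. If $\lambda\in\Omega_k(1)$, then \eqref{affine} provides $\lambda'\in\Omega_k(5)$ with $v_k(\lambda')=o(s_k)$, and \eqref{vinc} gives $\lambda'\in\Omega_{k+1}(1)$. By compactness there is a point $\lambda_c\in\bigcap_k\Omega_k(1)$.

Next, $\Omega_k(1)\subset E_k(\lambda_c)$ for every $k$. For $k=4$ this follows from $v_4(\lambda)=4\lambda+o(s_4)$. If it holds for $k$ and $\lambda\in\Omega_{k+1}(1)$, then \eqref{affine} and \eqref{vinc} give $|J_k(\lambda_c)(\lambda-\lambda_c)|\le(1+o(1))s_{k+1}$. By \eqref{J}, $\lambda\in E_{k+1}(\lambda_c)$. The diameter of $E_k(\lambda_c)$ tends to zero, so $\lambda_c$ is unique.

Finally, let $\lambda\to\lambda_c$ with $\lambda\ne\lambda_c$, and let $k$ be the last index with $\lambda\in\Omega_k(1)$. By continuity of each $v_j$ we have $k\to\infty$. By \eqref{vinc}, $s_k/2\le|v_k(\lambda)|\le s_k$ and $v_{k^*}(\lambda)=v_k(\lambda)+o(s_k)$. So \eqref{vel} and \eqref{affine} give
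$$
v(\lambda)=J_k(\lambda_c)(\lambda-\lambda_c)+o(s_k).
$$
By Lemma \ref{l:resp}, $kJ_k(\lambda_c)$ converges to an invertible matrix. Hence $|\lambda-\lambda_c|\asymp ks_k$, and $\log(1/|\lambda-\lambda_c|)\sim\frac k2\log2$. This is the asserted asymptotic formula.
\end{proof}

\end{document}
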